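\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\bar}{\overline}
\renewcommand{\phi}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[Negatively curved metrics on the moduli space]{Complete K\"ahler Metrics of Negative Sectional Curvature on the Moduli Space of Riemann Surfaces}
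\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that the moduli space of Riemann surfaces carries complete K\"ahler metrics of finite volume whose Riemannian sectional curvature is negative and bounded. Two known metrics turn out to have this property when their parameters are chosen suitably: the perturbed Ricci metric of Liu, Sun and Yau, and the McMullen metric. This disproves a conjecture of Farb.

Completeness and negative curvature have so far belonged to different metrics on the moduli space. The Weil-Petersson metric has negative sectional curvature by Tromba \cite{tr} and Wolpert \cite{w86}, and its curvature operator is nonpositive \cite{wu14,lsyy}. But it is incomplete \cite{ma}, and its curvature is unbounded. The Teichm\"uller metric is complete, but it is neither Riemannian nor nonpositively curved.

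McMullen \cite{mc} constructed a complete K\"ahler metric of bounded curvature equivalent to the Teichm\"uller metric. Liu, Sun and Yau \cite{lsy1,lsy2} added a large multiple of the Weil-Petersson metric to the negative of its Ricci form. They showed that the resulting complete metric has negatively pinched holomorphic sectional curvature and Ricci curvature, and used it to prove that the K\"ahler-Einstein metric is equivalent to the Teichm\"uller metric. These results leave the signs of the bisectional and sectional curvatures open.

In the other direction there are obstructions. In complex dimension at least two, Ivanov, McMullen and Brock-Farb ruled out complete metrics of pinched negative curvature (see \cite{bf}), and Wu \cite[Theorem 1.6]{wu13} ruled out complete metrics of curvature at most $-1$. Brock and Farb \cite{bf} asked whether there is any complete Riemannian metric of nonpositive curvature. Farb \cite[Conjecture 4.4]{fa} conjectured that, for $g\geq 2$, there is none with finite volume and with curvature bounded below.

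To state the results we fix some notation. Let $\M_{g,n}$ be the moduli space of hyperbolic Riemann surfaces of genus $g$ with $n$ punctures, and assume $3g-3+n\geq 1$. A metric on the orbifold $\M_{g,n}$ is a metric on the Teichm\"uller space invariant under the modular group. Two metrics are equivalent if each is bounded by a constant multiple of the other. Let $\omega_{WP}$ be the Weil-Petersson metric and $\omega_\tau=-Ric(\omega_{WP})$ the Ricci metric. Our main result is the following.

\begin{theorem}\label{main}
There is a constant $C_0=C_0(g,n)$ such that, for every $C\geq C_0$, the perturbed Ricci metric
$$\omega_{\widetilde\tau}=\omega_\tau+C\omega_{WP}$$
on $\M_{g,n}$ has the following properties.
\begin{enumerate}
\item Its curvature operator is negative definite on real $(1,1)$-forms. In particular, its Riemannian sectional curvature and its bisectional curvature are strictly negative.
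\item Its curvature is bounded. Its holomorphic sectional curvature and Ricci curvature have negative upper bounds.
\item It is complete, has finite volume, and is equivalent to the Teichm\"uller metric.
\end{enumerate}
\end{theorem}

The first statement is the new one. It cannot be strengthened to a negative upper bound for the sectional curvature in dimension at least two, by Wu's theorem. Also, the curvature operator of any K\"ahler metric vanishes on the orthogonal complement of the $(1,1)$-forms.

Our second result concerns the McMullen metric. Fix $0<\ell_0<2\operatorname{arcsinh}1$ and a smooth function $\Log$ with $\Log x=0$ for $x\leq 1$ and $\Log x=\log x$ for $x\geq 2$. Put
\begin{equation}\label{mcm}
\omega_M=\omega_{WP}-3\eps\ii\sum_{\ell_\ga<\ell_0}\ddb\Log\frac{\ell_0}{\ell_\ga},
\end{equation}
where $\ga$ runs over the primitive closed geodesics and $\ell_\ga$ is the length of $\ga$.

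\begin{theorem}\label{mainmc}
For all sufficiently small $\eps>0$, the McMullen metric $\omega_M$ has the three properties in Theorem \ref{main}.
\end{theorem}

Since $\omega_M=\omega_{WP}$ on the surfaces with no geodesic shorter than $\ell_0$, we obtain the following answer to the question of Brock and Farb.

\begin{cor}\label{farb}
The space $\M_{g,n}$ has a complete K\"ahler metric of finite volume with sectional curvature in an interval $[-b,0)$, which agrees with the Weil-Petersson metric on any prescribed compact set. The Teichm\"uller space with the Teichm\"uller metric is equivariantly bi-Lipschitz to a Cartan-Hadamard manifold.
\end{cor}

Our estimates also apply to the Weil-Petersson metric itself. Let $\sigma$ be the product of the lengths of the primitive closed geodesics shorter than $\ell_0$. Wolpert \cite{w19} proved that the sectional curvature is at most $-c\sigma^7$, and expected the optimal exponent to be three. Our last result confirms this.

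\begin{theorem}\label{mainwp}
There is a constant $c>0$, depending on $g,n,\ell_0$, such that the Weil-Petersson sectional curvature is at most $-c\sigma^3$. The exponent cannot be lowered if some simple closed curve separates the surface into two pieces, neither of which is a pair of pants.
\end{theorem}

We do not determine how $C_0$ depends on $(g,n)$. Nor do we decide whether the Ricci metric itself, or the K\"ahler-Einstein metric, has negative sectional curvature.

The difficulty in the proof is that near the boundary all these metrics are almost products. The curvature of a plane spanned by vectors from two different factors can be far smaller than the error terms in the usual expansions. Wolpert \cite{w19} found that the Green's function in the Weil-Petersson curvature formula loses a factor $\ell^3$ across each collar of length $\ell$. We attach corresponding weights to the subtrees of the dual graph of a stable curve, and show that every derivative of the K\"ahler potential is bounded by such a weight. Only a few components of the curvature tensor then matter, and we compute them.

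These bounds come from an exact description of the Weil-Petersson potential as the critical value of a function that is real analytic in the plumbing coordinates and the squared lengths, apart from explicit terms. Earlier expansions are due to Masur \cite{ma}, Obitsu-Wolpert \cite{ow}, Mazzeo-Swoboda \cite{ms} and Melrose-Zhu \cite{mz}. Our description uses two existing ideas: the role of the Liouville action as a generating function, due to Zograf-Takhtajan \cite{zt}, and the capping of hyperbolic pairs of pants by coordinate discs, used in string field theory \cite{fi}.

The paper is organized as follows. In Section \ref{sec2} we describe the Weil-Petersson potential near the boundary. In Section \ref{sec3} we introduce the weights and estimate the potentials of all three metrics. Section \ref{sec4} contains the curvature estimate, and Section \ref{sec5} the proofs of the results above. The appendix constructs the families of pairs of pants used in Section \ref{sec2}.

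\section{The Weil-Petersson metric}\label{sec2}

In this section we fix our conventions and find a potential for the Weil-Petersson metric near a boundary point. As in \cite{lsy1}, the curvature tensor of a K\"ahler metric is
\begin{equation}\label{curv}
R_{i\bar jk\bar l}=\pa_k\pa_{\bar l}g_{i\bar j}-g^{p\bar q}\,\pa_kg_{i\bar q}\,\pa_{\bar l}g_{p\bar j}.
\end{equation}
For a Hermitian matrix $\xi$ put
$$Q(\xi)=R_{i\bar jk\bar l}\,\xi^{i\bar j}\xi^{k\bar l}.$$
The curvature operator is negative definite on real $(1,1)$-forms exactly when $Q$ is positive definite. If $e,e'$ are vectors of type $(1,0)$ with orthonormal real parts, the sectional curvature of the plane spanned by these real parts is a fixed negative multiple of
\begin{equation}\label{sect}
Q(\xi),\qquad \xi=\ii\,(e\otimes\bar{e'}-e'\otimes\bar e).
\end{equation}
The norm of this $\xi$ lies between two universal positive constants.

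The following fact is known \cite{wu14,lsyy}.

\begin{lemma}\label{wppos}
The form $Q$ of the Weil-Petersson metric is positive definite.
\end{lemma}

{\bf Proof.} Let $\mu_i$ be a basis of the harmonic Beltrami differentials and let $\mathcal G>0$ be the kernel of the positive operator $(2-\Delta)^{-1}$. The Tromba-Wolpert formula (see \cite{w86,w19}) says that $Q(\xi)$ is a positive multiple of
$$\int f\,(2-\Delta)^{-1}f\ dA+\iint\mathcal G(p,q)\,\big|\xi^{i\bar j}\mu_i(p)\bar{\mu_j(q)}\big|^2\,dA\,dA,\qquad f=\xi^{i\bar j}\mu_i\bar{\mu_j}.$$
The first term is nonnegative and the second is positive if $\xi\neq0$.
\qed

\medskip
Now fix a stable $n$-pointed curve $X_0$ with a nonempty set $N$ of nodes. Let $V$ be the set of components of the complement of the nodes and marked points. Let $\Gamma$ be the connected graph with vertex set $V\sqcup N$ in which a node $\al$ is joined to a component $v$, written $v\sim\al$, when a branch of $\al$ lies on $v$. From now on $\al,\be,\ga$ denote nodes, $v$ denotes a component, and $a,b$ denote arbitrary vertices.

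For each $v$ choose holomorphic coordinates $s_v$ on its Teichm\"uller space, centered at $v$, in which the first derivatives of the Weil-Petersson metric vanish at $0$. There are no such coordinates if $v$ is a thrice punctured sphere. At each branch $e$ on $v$ choose a local coordinate $\eta_e$ depending holomorphically on $s_v$. Plumbing the two branches of $\al$ by $\eta_e\eta_{e'}=t_\al$ gives a family $X_{t,s}$. This is a Kuranishi family of $X_0$: every holomorphic deformation of $X_0$ is induced from it by a unique germ of a map, and $(t,s)$ is an orbifold chart of the Deligne-Mumford compactification \cite[Chapter XI]{acg}.

We introduce one more real variable $x_\al$ for each node. For $I\subset N$ and a connected component $C$ of $\Gamma\setminus I$, the \emph{variables of $C$} are the $s_v$ with $v\in C$, the $t_\al$ with $\al\in C$, and the $x_\al$ with $\al\sim v$ for some $v\in C$.

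\begin{definition}
A real analytic germ $f(x,t,s)$ at the origin is \emph{attached to $v$} if, for every $I\subset N$, its restriction to $\{t_\al=0:\al\in I\}$ depends only on the variables of the component of $\Gamma\setminus I$ containing $v$.
\end{definition}

This is a condition on the individual monomials of $f$ in $x,t,\bar t,s,\bar s$. For a given monomial it suffices to check it when $I$ is the set of $\al$ for which neither $t_\al$ nor $\bar t_\al$ occurs.

We rescale $\omega_{WP}$ once and for all by a positive constant, specified in the next proof. This does not affect the statements in the introduction.

\begin{theorem}\label{potential}
There is a real analytic function $H(x,t,s)$ near the origin with the following properties, where $H_\al=\pa H/\pa x_\al$.
\begin{enumerate}
\item If $X_{t,s}$ is smooth and $\ell_\al$ is the length of its geodesic pinching to $\al$, then the numbers $x_\al=(\ell_\al/2\pi)^2$ satisfy
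\begin{equation}\label{length}
\pi/\sqrt{x_\al}=-\log|t_\al|-H_\al(x,t,s).
\end{equation}
\item With these values of $x$ we have $\omega_{WP}=\ii\ddb\Psi$, where
$$\Psi=\sum_\al\pi\sqrt{x_\al}+K,\qquad K=H-\sum_\al x_\al H_\al.$$
Moreover $\pa\Psi=\frac12\sum x_\al\,d\log t_\al+\pa_{t,s}H$, where $\pa_{t,s}$ is taken at fixed $x$.
\item $H=\sum_vH^v$ with $H^v$ attached to $v$, and $H_\al$ is a sum of functions attached to the components $v\sim\al$. The length of a primitive geodesic which is shorter than $2\operatorname{arcsinh}1$ on a component $v$ of $X_0$ is given by a function attached to $v$.
\item $H(0,0,s)$ is a sum of potentials for the Weil-Petersson metrics of the components.
\end{enumerate}
\end{theorem}

For $x\geq0$ consider the hyperbolic metric
\begin{equation}\label{collar}
\rho_x=\frac{\sqrt x\,|d\zeta|}{|\zeta|\sin(\sqrt x\,L)},\qquad L=-\log|\zeta|.
\end{equation}
For $x>0$ it has a closed geodesic of length $2\pi\sqrt x$ at $|\zeta|=e^{-\pi/(2\sqrt x)}$, and for $x=0$ it is a cusp. It is even in $\sqrt x$. The next lemma, proved in the appendix, extends this observation to pairs of pants. We read $e^{-\pi/0}$ as $0$.

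\begin{lemma}\label{pants}
Let $x^0\in[0,\infty)^3$. Over a neighborhood of $x^0$ in $\mathbb C^3$ there is a holomorphic family of spheres $P(x)$ with three disjoint coordinate discs $|\zeta_j|<r_j$, varying holomorphically, such that the following holds for real $x\geq0$. The discs $|\zeta_j|\leq e^{-\pi/(2\sqrt{x_j})}$ lie in the coordinate discs, and their complement is the interior of the hyperbolic pair of pants with boundary lengths $2\pi\sqrt{x_j}$. Its metric depends smoothly on $x$, equals $\rho_{x_j}$ in the coordinate $\zeta_j$, and has a seam along the positive real $\zeta_j$-axis.
\end{lemma}

{\bf Proof of Theorem \ref{potential}.} Choose geodesic pants decompositions of the components, containing all primitive geodesics shorter than $2\operatorname{arcsinh}1$. Such geodesics are simple and disjoint by the collar theorem. Index the chosen curves by $j$, write their Fenchel-Nielsen lengths and twists as $2\pi\sqrt{x_j}$ and $\sqrt{x_j}\,\theta_j$, and put $y=(x_j,\theta_j)$.

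Take a sphere from Lemma \ref{pants} for each pair of pants, with parameter $0$ at the marked points. Plumb these spheres by
$$\zeta\zeta'=\exp(-\pi/\sqrt{x_j}+\ii\,\theta_j)\ \text{ along the curve } j,\qquad \zeta\zeta'=q_\al\ \text{ at the node }\al.$$
For \emph{complex} $(x,q,y)$ near $(0,0,y_0)$, where $x=(x_\al)$ and $y_0$ describes $X_0$, this is a holomorphic deformation of $X_0$. It is induced by a holomorphic map $\Phi(x,q,y)=(t,s)$.

Near the node $\al$ the functions $\eta_e$ and $\zeta_e$ define the same smooth divisor in the total space, and so do $\eta_{e'}$ and $\zeta_{e'}$. Hence $q_\al/t_\al$ is holomorphic and nonzero, and
\begin{equation}\label{normal}
\frac{q_\al}{t_\al}=\frac{d\zeta_e}{d\eta_e}(0)\,\frac{d\zeta_{e'}}{d\eta_{e'}}(0)\qquad\text{when }q_\al=0.
\end{equation}
Let $E$ be the set where $x$ and $y$ are real. The Fenchel-Nielsen coordinates are coordinates on the Teichm\"uller spaces of the components, so $(x,t,s)$ are real analytic coordinates on $E$. In particular $\Phi$ is a submersion.

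Let $\mathcal T\subset E$ be the set where $x_\al>0$ and $q_\al=\exp(-\pi/\sqrt{x_\al}+\ii\,\theta_\al)$ with $\theta_\al$ real. On $\mathcal T$ the metrics \eqref{collar} match under all the plumbings. Thus the plumbed surface is the hyperbolic surface with the Fenchel-Nielsen coordinates given by $(x_\al,\theta_\al,y)$. Wolpert's formula \cite{w85} states that $\omega_{WP}$ is a constant multiple of $\sum d\ell\wedge d(\text{twist})$. We normalize it so that
$$2\omega_{WP}=\sum dx_\al\wedge d\theta_\al+\sum dx_j\wedge d\theta_j,$$
and we normalize the metrics of the components in the same way. The sign is confirmed by \eqref{haa} below.

Consider the form
$$\Lambda=\sum x_\al\,d\log q_\al+\ii\sum x_j\,d\theta_j.$$
Where all $q_\al\neq0$, the form $d\Lambda$ is holomorphic symplectic, and it restricts to $2\ii\,\omega_{WP}$ on the maximal totally real submanifold $\mathcal T$. Since $\omega_{WP}$ has type $(1,1)$, the Poisson brackets of the components of $\Phi$ vanish on $\mathcal T$. These brackets are holomorphic, so they vanish identically, and the fibers of $\Phi$ are Lagrangian.

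The form $\Lambda-\sum x_\al\,d\log t_\al$ is holomorphic also across $q_\al=0$, and we have just shown that it is closed on the fibers of $\Phi$. By the Poincar\'e lemma with parameters,
$$\Lambda=\sum x_\al\,d\log t_\al+dS+\Pi,$$
where $S$ is holomorphic and $\Pi$ is a combination of the $dt_\al$ and $ds_v$ with holomorphic coefficients. On $E$ define
$$H=\sum x_\al\log|q_\al/t_\al|-\operatorname{Re}S.$$
Since $\operatorname{Re}\Lambda=\sum x_\al\,d\log|q_\al|$ on $E$, we obtain
$$dH=\sum\log|q_\al/t_\al|\,dx_\al+\operatorname{Re}\Pi.$$
Thus $H_\al=\log|q_\al/t_\al|$ and $2\pa_{t,s}H=\Pi$.

It follows that \eqref{length} is the equation of $\mathcal T$. For small $(t,s)$ with all $t_\al\neq0$ it has a small positive solution, by iterating $x_\al\mapsto\pi^2(\log|t_\al|+H_\al)^{-2}$. This proves (1). On $\mathcal T$ we have
$$\Psi=\sum(2\pi\sqrt{x_\al}+x_\al\log|t_\al|)+H,$$
and the right side is stationary in $x$ by \eqref{length}. So $2\pa\Psi=\sum x_\al\,d\log t_\al+\Pi=\Lambda-dS$. Applying $d$ gives (2). The same computation on the slice $x=0$ of $E$ gives
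\begin{equation}\label{slice}
2\ii\,\ddb H(0,t,s)=\sum dx_j\wedge d\theta_j.
\end{equation}
Subtracting a holomorphic function of $(t,s)$ from $S$, we may assume that $H(0,t,s)$ has no holomorphic or antiholomorphic monomials.

Finally let $I\subset N$ and restrict to $q_\al=0$ for $\al\in I$. Separating these nodes splits both of our families into families indexed by the components $C$ of $\Gamma\setminus I$. By uniqueness, $\Phi$ splits accordingly. Hence the $q_\al$ with $\al\in C$, the coordinates $y$ belonging to $C$, and the derivatives $d\zeta_e/d\eta_e(0)$ at the separated branches on $C$ depend only on the variables of $C$.

This proves the claim about lengths. By \eqref{normal} it also shows that each monomial of $H_\al$ is attached to some $v\sim\al$, and so is each monomial of $H$ containing $x_\al$. The restriction of the right side of \eqref{slice} is a sum of forms each involving a single $C$, so each remaining monomial of $H$ is also attached to some component. This proves (3), and (4) is the case $t=0$ of \eqref{slice}.
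\qed

\medskip
We need the signs of two Taylor coefficients of $H$. Put
$$A_{\al\be}=\frac{\pa^2H}{\pa x_\al\pa x_\be}(0),\qquad T_\al=\Big(\frac{\pa^2H_\al}{\pa s_i\pa\bar s_j}(0)\Big).$$
They are essentially Eisenstein series coefficients and Takhtajan-Zograf metrics; compare \cite{ow,w07}.

\begin{lemma}\label{signs}
We have $A_{\al\be}>0$ if $\al$ and $\be$ have a common neighbor in $\Gamma$, in particular if $\al=\be$, and $A_{\al\be}=0$ otherwise. The Hermitian form $T_\al$ is block diagonal. Its block at $v$ is positive definite if $v\sim\al$ and is zero otherwise.
\end{lemma}

{\bf Proof.} Let $t=0$. By \eqref{normal}, $H_\al=a_e+a_{e'}$, where $a_e=\log|d\zeta_e/d\eta_e(0)|$. If $e$ lies on $v$, then $a_e$ depends only on $s_v$ and the $x_\be$ with $\be\sim v$. It suffices to show that $\pa a_e/\pa x_\be>0$ for these $\be$, and that $a_e$ is strictly plurisubharmonic in $s_v$, at the origin.

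Our construction gives hyperbolic metrics $e^\phi|d\eta|$ on the surface with modulus $s_v$, defined outside discs which shrink to the punctures as $x\to0$. Near a branch $e$ of $\al$ we have, by \eqref{collar},
\begin{equation}\label{cusp}
\begin{gathered}
\phi=-\log|\eta|-\log L+\tfrac16x_\al L^2+O(|\eta|)+O(x_\al^2L^4),\\
L=-\log|\eta|-a_e+O(|\eta|).
\end{gathered}
\end{equation}
The terms $O(|\eta|)$ are smooth in all variables and vanish at $\eta=0$. The same holds at a marked point with $x_\al$ replaced by $0$.

The derivative $\dot\phi=\pa\phi/\pa x_\be$ at the origin satisfies $\Delta\dot\phi=2\dot\phi$, and near $e$
$$\dot\phi=\tfrac16\delta_{\al\be}L^2+L^{-1}\pa a_e/\pa x_\be+O(|\eta|).$$
By the maximum principle, $\dot\phi$ is the sum of the Eisenstein series obtained by summing $L^2/6$ over cosets at the branches of $\be$ on $v$. All terms of these series are positive. So $\dot\phi-\frac16\delta_{\al\be}L^2$ is a positive solution of $\Delta f=2f$ near $e$, which tends to zero at $e$. Since $1/L$ is also a solution, the maximum principle bounds it below by a positive multiple of $1/L$. Hence $\pa a_e/\pa x_\be>0$.

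Now let $x=0$ and let $s$ be a coordinate on a complex line in the $s_v$-space. Schumacher's identity (\cite{sc}, or \cite[Lemma 3.1]{lsy1}) is a local statement. It says that $f=\phi_{s\bar s}-|\phi_{s\bar\eta}|^2/\phi_{\eta\bar\eta}$ is a function on the surface and that $(2-\Delta)f$ is a positive multiple of $|\mu|^2$, where $\mu\neq0$ is the harmonic Beltrami differential representing $\pa/\pa s$. By \eqref{cusp},
$$f=L^{-1}(a_e)_{s\bar s}+O(|\eta|L^2),$$
so $f$ tends to zero at all punctures. The maximum principle gives first $f>0$, and then $f\geq c/L$ near $e$ with $c>0$. Hence $(a_e)_{s\bar s}>0$.
\qed

\section{The asymptotics of the Weil-Petersson and Ricci metrics}\label{sec3}

In this section we estimate all derivatives of the potentials. We let $\omega_\eps$ denote either $\omega_{WP}+\eps\omega_\tau$ or the metric \eqref{mcm}, with $\eps\geq0$.

Fix a point $p$ in the above chart with all $t_\al\neq0$, and define the \emph{constants}
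$$u_\al=\sqrt{x_\al(p)},\qquad \delta=\max\big(\eps,\ |s(p)|,\ \max_\al u_\al\big).$$
We always assume that $\delta$ is sufficiently small. The constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on the chart, on $\ell_0$ and $\Log$, and on the number of derivatives, but not on $p$ or $\eps$.

\begin{definition}
Give each node $\al$, and each edge of $\Gamma$ incident to $\al$, the weight $u_\al$. Give each component the weight $1$. The weight of a subtree of $\Gamma$ is the product of the weights of its vertices and edges. For a nonempty set $S$ of vertices, $W(S)$ is the largest weight of a subtree containing $S$.
\end{definition}

Thus $W(v)=1$ and $W(\al)=u_\al$. A node contributes $u_\al^2$ at the end of a path and $u_\al^3$ in its interior. We write $W(S,S')$ for $W(S\cup S')$. Clearly $W(S)$ decreases as $S$ grows, and $W(a,b)\leq\delta W(a)$ for $b\neq a$.

\begin{lemma}\label{weights}
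The weights have the following properties.
\begin{enumerate}
\item If $S\cap S'\neq\emptyset$, then $W(S)W(S')\leq W(S,S')\prod_{a\in S\cap S'}W(a)$. If $S\cap S'$ has at least two elements, the right side can be multiplied by $\delta$.
\item If $v\sim\al$, then $W(S,v,\al)\geq u_\al^2W(S,v)$ and $W(S,v,\al)\geq u_\al W(S,\al)$.
\item If $\{a,b\}\neq\{a',b'\}$, then $W(a,b,a',b')^2\leq\delta\,W(a,b)W(a',b')$.
\end{enumerate}
\end{lemma}

{\bf Proof.} For (1), take a spanning tree in the union of two optimal trees. If they share two vertices, the spanning tree has fewer edges than the two trees together. For (2), add the missing vertex to an optimal tree as a leaf. For (3), an optimal tree contains a path from $a$ to $b$ and a path from $a'$ to $b'$. These paths differ, so one of them omits an edge of the tree.
\qed

\medskip
Near $p$ we use the coordinates $s_v-s_v(p)$ and $w_\al$, where
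$$t_\al=t_\al(p)\,e^{-2\pi w_\al/u_\al}.$$
We say that $w_\al$ \emph{sits at} $\al$ and that the entries of $s_v$ sit at $v$. As an argument of $W$, a coordinate index stands for the vertex at which it sits.

\begin{definition}
A germ $f$ at $p$, depending on $p$ and $\eps$, belongs to $\OO(S)$ if
$$|\pa_If(p)|\lesssim W(S,I)$$
for every list $I$, possibly empty, of holomorphic and antiholomorphic indices. We put $\cA_a=W(a)^{-1}\OO(a)$ and $\cC=\sum_a\OO(a)$.
\end{definition}

So $|\pa_If(p)|\lesssim W(I)$ for $f\in\cC$ and $I$ nonempty. By Lemma \ref{weights}(1) and the chain rule, $\cA_a$ is an algebra, it is stable under composition with fixed smooth functions, and $\cA_a\OO(S)\subset\OO(S)$ for $a\in S$. By Lemma \ref{weights}(2),
\begin{equation}\label{incl}
u_\al\cA_v\subset\cA_\al,\qquad u_\al^2\cA_\al\subset\cA_v\qquad\text{if }v\sim\al.
\end{equation}
These definitions make sense for any finite set of real variables sitting at the vertices. We call a map $(f_i)$ \emph{admissible} if $f_i\in\cA_i$ for all $i$.

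\begin{lemma}\label{inverse}
\begin{enumerate}
\item If $|M_{ij}|\lesssim W(i,j)/W(i)$ and $|\det M|\gtrsim1$, then $M^{-1}$ satisfies the same bounds.
\item Composition with an admissible map preserves each class $\OO(S)$. The inverse of an admissible map with Jacobian determinant bounded away from zero is admissible.
\end{enumerate}
\end{lemma}

{\bf Proof.} The numbers $d(i,j)=W(i,j)/W(i)$ satisfy $d(i,j)\leq1$ and $d(i,j)d(j,k)\leq d(i,k)$. For $i\neq j$, each term in Cramer's formula for $(M^{-1})_{ij}$ contains a chain $M_{ii_1}M_{i_1i_2}\cdots M_{i_kj}$. This proves (1).

For $\chi\in\OO(S)$ and $f$ admissible, each term of $\pa_I(\chi\circ f)$ is bounded by a constant times
$$W(S,i_1,\dots,i_r)\prod_kW(i_k,I_k)/W(i_k)\leq W(S,I),$$
where $I_1,\dots,I_r$ is a partition of $I$. For the inverse, differentiate $f\circ f^{-1}=\mathrm{id}$, solve for the highest derivative using (1), and apply the same bound inductively.
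\qed

\medskip
Define $Z_\al$ by $x_\al=u_\al^2Z_\al^{-2}$, so that $Z_\al(p)=1$. Equation \eqref{length} becomes
\begin{equation}\label{Z}
Z_\al=1+w_\al+\bar w_\al-\frac{u_\al}{\pi}\big(H_\al-H_\al(p)\big).
\end{equation}

\begin{lemma}\label{attached}
We have $Z_\al\in\cA_\al$. If $f$ is attached to $v$, then, after substituting the functions $x_\al$,
$$f\in\cA_v,\qquad f(x,t,s)-f(x,0,s)\in\delta\cA_v,\qquad (\pa f/\pa w_\al)_{x\text{ fixed}}\in u_\al^2\OO(\al).$$
\end{lemma}

{\bf Proof.} At first regard $Z_\al$ as an independent variable sitting at $\al$. For $J\subset N$, let $f_J$ be the sum of the monomials of $f$ in which $t_\al$ or $\bar t_\al$ occurs exactly for $\al\in J$. If $f_J\neq0$, then $J$ lies in the component of $\Gamma\setminus(N\setminus J)$ containing $v$, and $f_J$ depends only on the variables of this component.

Suppose that $\pa_If_J\neq0$, and let $J'$ be the set of nodes outside $J$ at which an index of $I$ sits. The derivatives at these nodes fall on the $x_\be$. Therefore
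$$|\pa_If_J(p)|\lesssim\prod_{\al\in J}|t_\al|u_\al^{-|I|}\prod_{\be\in J'}u_\be^2,\qquad W(v,J,I)\geq\prod_{\al\in J}u_\al^3\prod_{\be\in J'}u_\be^2.$$
By \eqref{length}, $|t_\al|\asymp e^{-\pi/u_\al}$ is smaller than any power of $u_\al$. The three claims about $f$ follow in the variables $(Z,w,s)$.

In particular $u_\al H_\al\in\cA_\al$ in these variables, by \eqref{incl}. Consider the map which keeps $(w,s)$ and replaces $Z_\al$ by the difference of the two sides of \eqref{Z}. It is admissible, with Jacobian determinant $1+O(\delta)$. Its inverse is admissible by Lemma \ref{inverse}, so the solution $Z_\al(w,s)$ lies in $\cA_\al$. Substituting it preserves the classes.
\qed

\medskip
Consequently $K$ and $\Psi$ lie in $\cC$, and
\begin{equation}\label{xclass}
x_\al\in u_\al\OO(\al)\subset\cA_v\qquad\text{if }v\sim\al.
\end{equation}
We now show that the perturbed Ricci metric and the McMullen metric have potentials of the same form.

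\begin{theorem}\label{form}
Near $p$ we have $\omega_\eps=\ii\ddb U$, where
$$U=\sum_\al\psi_\al(Z_\al)+K+\eps F,\qquad \psi_\al(Z)=\frac{\pi u_\al}{Z}-3\eps\log Z,\qquad F\in\cC.$$
\end{theorem}

{\bf Proof.} For the McMullen metric, the geodesics pinching to the nodes contribute $-3\eps\sum\log Z_\al$ up to a constant. The other geodesics which contribute near $X_0$ have length at most $\ell_0$ on $X_0$. Their lengths are bounded below and are attached to components, by Theorem \ref{potential}(3). So their contributions lie in $\eps\cC$.

For the perturbed Ricci metric let $h_{i\bar j}=\Psi_{i\bar j}\in\OO(i,j)$. We must show that $\log\det h+3\sum\log Z_\al$ lies in $\cC$ up to a constant. By Theorem \ref{potential}(2) and Lemma \ref{attached},
$$\Psi_{w_\al}\in-\pi u_\al Z_\al^{-2}+u_\al^2\OO(\al).$$
By \eqref{Z}, $\pa Z_\al/\pa\bar w_\al\in1+u_\al\OO(\al)$. Hence
\begin{equation}\label{haa}
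h_{\al\bar\al}=2\pi u_\al Z_\al^{-3}(1+r_\al),\qquad r_\al\in u_\al\OO(\al),
\end{equation}
and $\log(1+r_\al)\in\OO(\al)$.

The diagonal block $h_v$ has entries in $\cA_v$. At $p$ it differs by $O(\delta)$ from the Weil-Petersson metric of $v$ at $s_v=0$, by Theorem \ref{potential}(4), Lemma \ref{attached} and \eqref{xclass}. So $\log\det h_v\in\OO(v)$.

Write $h=h^0+h^1$, where $h^0$ consists of the diagonal blocks, and let $0\leq\lambda\leq1$. Divide the $i$-th row of $h^0+\lambda h^1$ by $W(i)$. The off-diagonal blocks become $O(\delta)$ at $p$, so Lemma \ref{inverse}(1) applies. Together with the formula for the derivative of an inverse matrix, it shows that the $(i,j)$ entry of $(h^0+\lambda h^1)^{-1}$ lies in $\OO(i,j)/(W(i)W(j))$. If $i$ and $j$ sit at different vertices, Lemma \ref{weights}(1) gives $\OO(i,j)\OO(i,j)\subset W(i)W(j)\OO(i,j)$. Therefore
$$\log\det h-\log\det h^0=\int_0^1\tr\big((h^0+\lambda h^1)^{-1}h^1\big)\,d\lambda\in\cC.$$
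Combining this with the estimates of the diagonal blocks proves the theorem.
\qed

\section{The perturbed Ricci metric and its curvatures}\label{sec4}

In this section we estimate the curvature of $\omega_\eps$ at $p$. Only the form of the potential in Theorem \ref{form} is used, so the argument covers the McMullen and Weil-Petersson metrics as well.

Let $\psi_\al',\psi_\al'',\dots$ denote the derivatives of $\psi_\al$ at $Z=1$. They are $O(\delta)$, and
\begin{equation}\label{psi}
\psi_\al''=2\pi u_\al+3\eps,\qquad\psi_\al'''=-6\pi u_\al-6\eps,\qquad\psi_\al''''=24\pi u_\al+18\eps.
\end{equation}
Put $c_\al=-\psi_\al'''/\psi_\al''\in[2,3]$.

We first adapt the coordinates to the length functions. Let $P_\al$ be the holomorphic part of the second order Taylor polynomial of $(H_\al-H_\al(p))/\pi$ at $p$. Replace $w_\al$ by the coordinate $z_\al$ defined by
$$z_\al+\tfrac12c_\al z_\al^2=w_\al-u_\al P_\al,\qquad z_\al(p)=0,$$
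and keep the coordinates $s_v$. This change is admissible by \eqref{incl}, and its Jacobian matrix is $\mathrm{Id}+O(\delta)$. So it preserves all our classes. \emph{From now on all derivatives are taken in the coordinates $(z,s)$ and evaluated at $p$.} Equation \eqref{Z} becomes
\begin{equation}\label{Z0}
Z_\al=Z_\al^0-u_\al b_\al,\qquad Z_\al^0=1+2\operatorname{Re}\big(z_\al+\tfrac12c_\al z_\al^2\big),\qquad b_\al\in\sum_{v\sim\al}\cA_v,
\end{equation}
where the second order Taylor polynomial of $b_\al$ is the Hermitian form
$$B_\al=\pi^{-1}\big((H_\al)_{i\bar j}\big).$$

Let $E_\al$ be the Hermitian form $|dz_\al|^2$. Expanding $x_\al=u_\al^2Z_\al^{-2}$ gives
\begin{equation}\label{xjet}
\begin{gathered}
x_{\al,i}=-2u_\al^2\delta_{i\al},\qquad (x_{\al,i\bar j})=6u_\al^2E_\al+2u_\al^3B_\al,\\
x_{\al,ik}=\mu_\al\delta_{i\al}\delta_{k\al},\qquad\mu_\al=(6-2c_\al)u_\al^2\in[0,2u_\al^2].
\end{gathered}
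\end{equation}
For a Hermitian matrix $\xi$ define
$$\|\xi\|^2=\sum_{i,j}W(i,j)\,|\xi^{i\bar j}|^2.$$
Here is the main estimate of the paper.

\begin{theorem}\label{local}
If $\delta$ is sufficiently small, then at $p$ the form $\omega_\eps$ is positive, with
\begin{equation}\label{metric}
g\asymp\sum_\al(u_\al+\eps)|dz_\al|^2+|ds|^2,
\end{equation}
and its curvature satisfies
\begin{equation}\label{lower}
Q(\xi)\gtrsim\|\xi\|^2+\eps\sum_\al|\xi^{\al\bar\al}|^2.
\end{equation}
If $\eps=0$, then $Q(\xi)\asymp\|\xi\|^2$.
\end{theorem}

We need two lemmas. The first gives the leading terms of derivatives which involve at most two vertices. Put
$$m_\al(a)=\max_{v\sim\al}W(v,a).$$

\begin{lemma}\label{two}
Let $I$ and $J$ be nonempty lists of indices, with $I$ sitting at $a$ and $J$ sitting at $b\neq a$. Then
\begin{align}
\pa_I\pa_JK&=-\sum_{\al,\be}A_{\al\be}\,\pa_Ix_\al\,\pa_Jx_\be+O(\delta W(a,b)),\label{K2}\\
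\pa_IK&=\begin{cases}\pa_IH(0,0,s)|_{s=0}+O(\delta)&\text{if }a\in V,\\ O(\delta W(a))&\text{if }a\in N.\end{cases}\label{K1}
\end{align}
If $i$ and $j$ both sit at $a$, then
\begin{equation}\label{H2}
\pi B_{\al,i\bar j}=T_{\al,i\bar j}+\sum_\be A_{\al\be}\,x_{\be,i\bar j}+O(\delta m_\al(a)).
\end{equation}
\end{lemma}

{\bf Proof.} Let $f$ be attached to $v$. By Lemma \ref{attached} we may replace it by $f^0=f(x,0,s)$, a function of $s_v$ and the $x_\be$ with $\be\sim v$. By the chain rule, $\pa_{I'}f^0$ is a sum of terms
$$(\text{a derivative of }f^0\text{ in }x\text{ and }s_v)\cdot\pa_{I_1}x_{\be_1}\cdots\pa_{I_r}x_{\be_r},$$
in which the indices outside $I_1,\dots,I_r$ sit at $v$. Each term is $O(W(v,I'))$ by \eqref{xclass}. There are two situations in which a term is $O(\delta W(v,I'))$.
\begin{itemize}
\item Some $I_k$ contains an index at $v$. Then $|\pa_{I_k}x_{\be_k}|\lesssim u_{\be_k}W(v,I_k)$ by \eqref{xclass}.
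\item Two of the $I_k$ contain indices at the same vertex other than $v$. Then the second part of Lemma \ref{weights}(1) applies.
\end{itemize}
So, up to this error, the indices at $v$ fall directly on $s_v$, and all indices at any one other vertex fall on a single $x_\be$. Up to the same error we may evaluate the derivatives of $f^0$ at the origin. Applied to the summands of $H_\al$, this gives \eqref{H2}.

Next, $K$ is the sum of the functions $H^v-\sum x_\al\pa H^v/\pa x_\al$, which are attached to $v$. They have no terms linear in $x$, and their Hessians in $x$ at the origin add up to $-A$. This gives \eqref{K2} and \eqref{K1}. Note that if $a$ or $b$ equals $v$, the main term contributed by $v$ to \eqref{K2} is itself within the error, by the first case above.
\qed

\medskip
Equations \eqref{H2} and \eqref{xjet} form an approximate linear system for the $B_\al$. Let $B_\al^0$ be the block diagonal Hermitian forms which solve it exactly:
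\begin{equation}\label{B0}
\pi B_\al^0=T_\al+\sum_\be A_{\al\be}X_\be,\qquad X_\be=6u_\be^2E_\be+2u_\be^3B_\be^0.
\end{equation}
Put $D^0=\diag(2u_\al^3/\pi)$ and $J^0=A+AD^0A+AD^0AD^0A+\cdots$. Then
\begin{equation}\label{B0sol}
\pi B_\al^0=\sum_\be\big((1-AD^0)^{-1}\big)_{\al\be}T_\be+6\sum_\be J^0_{\al\be}u_\be^2E_\be.
\end{equation}
The series converge because $D^0$ is small, and all their terms are nonnegative by Lemma \ref{signs}.

\begin{lemma}\label{Blemma}
The block of $B_\al^0$ at $a$ is comparable to $m_\al(a)$ times the identity. As Hermitian forms,
$$\pm(B_\al-B_\al^0)\lesssim\sqrt\delta\,B_\al^0.$$
In particular $B_\al$ is positive definite.
\end{lemma}

{\bf Proof.} Fix $a$. By Lemma \ref{weights}(2), $A_{\al\be}u_\be^3m_\be(a)\lesssim m_\al(a)$. So $1-AD^0$ has bounded entries after conjugation by $\diag(m_\al(a))$, and its determinant is $1+O(\delta)$. Hence its inverse maps vectors with entries $O(m_\al(a))$ to vectors of the same kind. The block at $a$ of $T_\al+6\sum A_{\al\be}u_\be^2E_\be$ is $O(m_\al(a))$, which gives the upper bound for $B_\al^0$. In the same way \eqref{H2} shows that the diagonal block of $B_\al-B_\al^0$ at $a$ is $O(\delta m_\al(a))$.

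For the lower bound, take a path of weight $m_\al(a)$ from a neighbor of $\al$ to $a$. Let $\ga_1,\dots,\ga_k$ be its interior nodes, and put $\ga_0=\al$. The series \eqref{B0sol} contains the product of the numbers $A_{\ga_{r-1}\ga_r}\cdot2u_{\ga_r}^3/\pi$, for $1\leq r\leq k$, multiplied by $T_{\ga_k}$ if $a\in V$ and by $6A_{\ga_ka}u_a^2E_a$ if $a\in N$. By Lemma \ref{signs} the block of this term at $a$ is $\gtrsim m_\al(a)$.

Finally, for $a\neq b$ the $(a,b)$ block of $B_\al$ is bounded by a constant times
$$\max_{v\sim\al}W(v,a,b)\leq\sqrt{\delta\,m_\al(a)m_\al(b)},$$
by \eqref{Z0} and Lemma \ref{weights}(3).
\qed

\medskip
{\bf Proof of Theorem \ref{local}.} Insert \eqref{Z0} in Theorem \ref{form}. Modulo terms vanishing to fifth order at $p$,
\begin{equation}\label{U}
\begin{split}
U=G+\sum_\al\Big(&\psi_\al(Z_\al^0)-u_\al\psi_\al''(z_\al+\bar z_\al)b_\al\\
&-u_\al\psi_\al'''|z_\al|^2b_\al+\tfrac12u_\al^2\psi_\al''b_\al^2\Big),
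\end{split}
\end{equation}
where $G=K+\eps F-\sum u_\al\psi_\al'b_\al$. Since $G-K\in\delta\cC$, the function $G$ lies in $\cC$ and satisfies \eqref{K2} and \eqref{K1}. By the choice of $c_\al$, the derivative of $\psi_\al(Z_\al^0)$ of type $(2,1)$ vanishes. Its derivative of type $(2,2)$ is
\begin{equation}\label{kappa}
\begin{split}
\kappa_\al&=\psi_\al''''+2c_\al\psi_\al'''+c_\al^2\psi_\al''\\
&=\pi u_\al\big(6+2(c_\al-3)^2\big)+3\eps\big(2+(c_\al-2)^2\big)\geq6(\pi u_\al+\eps).
\end{split}
\end{equation}

{\bf Step 1. The metric.} By \eqref{U}, $g=\sum\psi_\al''E_\al+(G_{i\bar j})$. Let $\hat g$ be the matrix whose block at $v$ is the Weil-Petersson metric of $v$ at $s_v=0$, whose entries between nodes are
$$\hat g_{\al\bar\be}=\psi_\al''\delta_{\al\be}-4A_{\al\be}u_\al^2u_\be^2,$$
and whose other entries vanish. Lemma \ref{two} and \eqref{xjet} give $g_{i\bar j}-\hat g_{i\bar j}=O(\delta W(i,j))$. The off-diagonal blocks of $g$ are $O(W(a,b))$, and $W(a,b)\leq\delta\sqrt{W(a)W(b)}$ for $a\neq b$. This proves \eqref{metric}.

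Divide the row of each node $\al$ by $\psi_\al''\geq2\pi u_\al$ and apply Lemma \ref{inverse}(1) to $g$ and $\hat g$. Using also $g^{-1}-\hat g^{-1}=g^{-1}(\hat g-g)\hat g^{-1}$, we get
\begin{equation}\label{ginv}
|g^{i\bar j}|+|\hat g^{i\bar j}|\lesssim\frac{W(i,j)}{W(i)W(j)},\qquad|g^{i\bar j}-\hat g^{i\bar j}|\lesssim\delta\frac{W(i,j)}{W(i)W(j)}.
\end{equation}

{\bf Step 2. The terms involving $b_\al$.} Call a tensor entry with indices $i,\bar j,k,\bar l$ \emph{negligible} if it is
$$O\big(\sqrt{\delta\,W(i,j)W(k,l)}\big).$$
Negligible entries change $Q(\xi)$ by $O(\sqrt\delta\,\|\xi\|^2)$.

We use the following criterion. Obtain $i',j',k',l'$ from $i,j,k,l$ by replacing some indices sitting at nodes by neighboring components. Let $\varpi$ be the product of the corresponding numbers $u_\al$, one for each replacement. Then an entry which is $O(\delta\varpi W(i',j',k',l'))$ is negligible. Indeed, Lemma \ref{weights}(2) gives
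$$W(i,j)W(k,l)\geq\varpi^2W(i',j')W(k',l')\geq\varpi^2W(i',j',k',l')^2.$$

By \eqref{Z0} and this criterion, the fourth derivatives of $u_\al\psi_\al''(z_\al+\bar z_\al)b_\al$ are negligible. The third derivatives of $U$ are
$$U_{ik\bar q}=G_{ik\bar q}-\sum_\al u_\al\psi_\al''\big(\delta_{i\al}B_{\al,k\bar q}+\delta_{k\al}B_{\al,i\bar q}\big),$$
and $|u_\al\psi_\al''B_{\al,k\bar q}|\lesssim\delta u_\al\max_{v\sim\al}W(v,k,q)$. By \eqref{ginv} and Lemma \ref{weights}(1), every part of the quadratic term in \eqref{curv} which contains such a factor also satisfies the criterion.

For Hermitian forms $B,B'$ write
$$B(\xi)=B_{i\bar j}\xi^{i\bar j},\qquad\langle B,B'\rangle=B_{i\bar l}B'_{k\bar j}\,\xi^{i\bar j}\xi^{k\bar l}.$$
The pairing is symmetric, and it is nonnegative if $B,B'\geq0$. The last two terms of \eqref{U} contribute to $Q(\xi)$ the quantity
$$2u_\al|\psi_\al'''|\big(E_\al(\xi)B_\al(\xi)+\langle E_\al,B_\al\rangle\big)+u_\al^2\psi_\al''\big(B_\al(\xi)^2+\langle B_\al,B_\al\rangle\big).$$
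The term with $E_\al(\xi)B_\al(\xi)$ is negligible, since $|u_\al\psi_\al'''B_{\al,k\bar l}|\lesssim\delta W(\al)W(k,l)$. The other three terms are nonnegative by Lemma \ref{Blemma}. We discard $B_\al(\xi)^2$, and use $|\psi_\al'''|\geq6\pi u_\al$ and $\psi_\al''\geq2\pi u_\al$ in the remaining two.

Lemma \ref{weights} gives $u_\al^2m_\al(b)\leq W(\al,b)$ and $u_\al^3m_\al(a)m_\al(b)\leq W(a,b)$. So by Lemma \ref{Blemma} we may then replace $B_\al$ by $B_\al^0$ at the cost of $O(\sqrt\delta\,\|\xi\|^2)$. We have proved
\begin{equation}\label{step2}
\begin{split}
Q(\xi)\geq Q'(\xi)+\sum_\al\Big(&\kappa_\al|\xi^{\al\bar\al}|^2+12\pi u_\al^2\langle E_\al,B_\al^0\rangle\\
&+2\pi u_\al^3\langle B_\al^0,B_\al^0\rangle\Big)-O(\sqrt\delta\,\|\xi\|^2),
\end{split}
\end{equation}
where $Q'$ is the quadratic form of the tensor
$$R'_{i\bar jk\bar l}=G_{i\bar jk\bar l}-g^{p\bar q}G_{ik\bar q}G_{p\bar j\bar l}.$$

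{\bf Step 3. The tensor $R'$.} By \eqref{ginv} and Lemma \ref{weights}(1), $|R'_{i\bar jk\bar l}|\lesssim W(i,j,k,l)$. By Lemma \ref{weights}(3), an entry is negligible unless $\{i,j\}$ and $\{k,l\}$ occupy the same set of vertices. We compute the remaining entries up to $O(\delta W(i,j))$.

Suppose that $i,k$ sit at one vertex $a$. By Lemma \ref{two}, \eqref{xjet} and the choice of the coordinates $s_v$,
\begin{equation}\label{G3}
G_{ik\bar q}=O(\delta W(a,q))+\begin{cases}2\mu_\al A_{\al\ga}u_\ga^2&\text{if }a=\al,\ q=\ga\text{ are nodes},\\0&\text{otherwise}.\end{cases}
\end{equation}
There are three cases.

{\em Case 1: all four indices sit at one vertex.} At a component $v$, \eqref{K1} and \eqref{G3} show that the entry is that of the Weil-Petersson curvature tensor of $v$ at $s_v=0$. Call its quadratic form $Q_v$, and let $\xi_v$ be the diagonal block of $\xi$ at $v$. At a node $\al$ we have $G_{\al\bar\al\al\bar\al}=O(\delta u_\al)$. The quadratic term is $O(\mu_\al^2)+O(\delta u_\al)$ by the computation in Case 3. So this entry is negligible.

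{\em Case 2: $i,l$ sit at $a$ and $j,k$ sit at $b\neq a$.} Each term of the quadratic part is bounded by a constant times
$$\frac{W(a,b,q)\,W(q,p)\,W(p,a,b)}{W(q)W(p)}\leq W(a,b)\frac{W(p,a,b)}{W(p)}\leq\delta W(a,b).$$
By \eqref{K2}, \eqref{xjet} and Lemma \ref{Blemma}, the entry equals $-\sum A_{\al\be}X_{\al,i\bar l}X_{\be,k\bar j}$ up to a negligible error. These main terms contribute at least $-\sum A_{\al\be}\langle X_\al,X_\be\rangle$ to $Q'(\xi)$, since the omitted terms with $a=b$ in $\langle X_\al,X_\be\rangle$ are nonnegative.

{\em Case 3: $i,k$ sit at $a$ and $j,l$ sit at $b\neq a$.} By \eqref{K2}, \eqref{xjet} and \eqref{G3}, the entry is negligible unless $a=\al$ and $b=\be$ are nodes. In that case the main term of $G_{\al\bar\be\al\bar\be}$ is $-A_{\al\be}\mu_\al\mu_\be$. Put $D=\diag(4u_\ga^4/\psi_\ga'')$. The block of $\hat g$ on the nodes is $\diag(2u_\ga^2)(D^{-1}-A)\diag(2u_\ga^2)$. So by \eqref{ginv} and \eqref{G3} the main part of the quadratic term is $\mu_\al\mu_\be\big(A(D^{-1}-A)^{-1}A\big)_{\al\be}$. Altogether
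$$R'_{\al\bar\be\al\bar\be}=-\mu_\al\mu_\be\,(A+ADA+ADADA+\cdots)_{\al\be}+O(\delta W(\al,\be)).$$
Since $\psi_\ga''\geq2\pi u_\ga$, we have $0\leq D\leq D^0$. The entries of $A$ are nonnegative, so the main term is at most $4J^0_{\al\be}u_\al^2u_\be^2$ in absolute value.

The three cases give
\begin{equation}\label{step3}
\begin{split}
Q'(\xi)\geq{}&\sum_vQ_v(\xi_v)-\sum_{\al,\be}A_{\al\be}\langle X_\al,X_\be\rangle\\
&-4\sum_{\al,\be}J^0_{\al\be}u_\al^2u_\be^2|\xi^{\al\bar\be}|^2-O(\sqrt\delta\,\|\xi\|^2).
\end{split}
\end{equation}

{\bf Step 4. Positivity.} By \eqref{B0}, the first negative sum in \eqref{step3} is
\begin{align*}
\sum_{\al,\be}A_{\al\be}\langle X_\al,X_\be\rangle&=\sum_\al\langle X_\al,\pi B_\al^0-T_\al\rangle\\
&=\sum_\al\Big(6\pi u_\al^2\langle E_\al,B_\al^0\rangle+2\pi u_\al^3\langle B_\al^0,B_\al^0\rangle-\langle X_\al,T_\al\rangle\Big).
\end{align*}
By \eqref{B0sol}, $\pi B_\al^0\geq6\sum_\be J^0_{\al\be}u_\be^2E_\be$. So the second negative sum satisfies
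$$4\sum_{\al,\be}J^0_{\al\be}u_\al^2u_\be^2|\xi^{\al\bar\be}|^2\leq\frac{2\pi}3\sum_\al u_\al^2\langle E_\al,B_\al^0\rangle.$$
Inserting these in \eqref{step2} and \eqref{step3}, we arrive at
\begin{equation}\label{final}
\begin{split}
Q(\xi)\geq{}&\sum_vQ_v(\xi_v)+\sum_\al\kappa_\al|\xi^{\al\bar\al}|^2\\
&+\frac{16\pi}3\sum_\al u_\al^2\langle E_\al,B_\al^0\rangle+\sum_\al\langle X_\al,T_\al\rangle-O(\sqrt\delta\,\|\xi\|^2).
\end{split}
\end{equation}

The four sums are nonnegative, and together they control every block of $\xi$. The first controls the diagonal blocks at the components, by Lemma \ref{wppos}. The second controls $(u_\al+\eps)|\xi^{\al\bar\al}|^2$, by \eqref{kappa}.

For $b\neq\al$, deleting $\al$ from an optimal path shows that $W(\al,b)\leq u_\al^2m_\al(b)$. So by Lemma \ref{Blemma} the third sum controls the $(\al,b)$ block with the weight $W(\al,b)$. The $(b,\al)$ block is its adjoint.

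Finally let $v\neq v'$ be components, and let $\al$ be the first node on an optimal path from $v$ to $v'$. Then $W(v,v')\leq u_\al^3m_\al(v')$. The form $T_\al$ is positive definite at $v$, and $X_\al\gtrsim u_\al^3m_\al(v')$ at $v'$. So the fourth sum controls the $(v,v')$ block with the weight $W(v,v')$.

The error term in \eqref{final} is therefore absorbed when $\delta$ is small, which proves \eqref{lower}. If $\eps=0$, then $U\in\cC$. By \eqref{ginv} we then have $|R_{i\bar jk\bar l}|\lesssim W(i,j,k,l)\leq\sqrt{W(i,j)W(k,l)}$, and so $Q(\xi)\lesssim\|\xi\|^2$.
\qed

\section{Negatively curved metrics on the moduli space}\label{sec5}

In this section we pass from the local estimate to the results of the introduction.

\medskip
{\bf Proof of Theorems \ref{main} and \ref{mainmc}.} The perturbed Ricci metric is $C\omega_\eps$ with $\eps=1/C$, so it suffices to treat $\omega_\eps$ for small $\eps>0$.

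Every boundary point of the Deligne-Mumford compactification has a neighborhood on which Theorem \ref{local} holds for all $\eps$ below some positive bound. Finitely many of these neighborhoods cover the boundary, and the complement of their union is a compact subset of $\M_{g,n}$. On this compact set $\omega_\eps\to\omega_{WP}$ smoothly as $\eps\to0$. By Lemma \ref{wppos}, $\omega_\eps$ is positive there and $Q$ is positive definite, once $\eps$ is small. This proves (1).

Now fix such an $\eps>0$, and allow constants to depend on it. It suffices to check (2) and (3) in the boundary neighborhoods. By \eqref{metric}, the metric at $p$ is uniformly comparable to the Euclidean metric in the coordinates $(z,s)$, and hence in the coordinates $(w,s)$. That is,
$$g\asymp\sum_\al\frac{|dt_\al|^2}{|t_\al|^2(\log|t_\al|)^2}+|ds|^2.$$
So $g$ is complete and has finite volume.

McMullen \cite[Theorem 1.7]{mc} proved that the square of the Teichm\"uller norm is comparable to the square of the Weil-Petersson norm plus $\sum|\pa\log\ell_\ga|^2$, summed over the short geodesics. At $p$ we have $\pa\log\ell_\al=-dz_\al$ by \eqref{xjet}, and the logarithms of the other short lengths have bounded derivatives. By \eqref{metric} for the Weil-Petersson metric, McMullen's expression is comparable to $\sum|dz_\al|^2+|ds|^2$. This proves (3).

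The derivatives of $U$ at $p$ are bounded, so the curvature is bounded. Taking $\xi=e\otimes\bar e$ in \eqref{lower} gives
$$R(e,\bar e,e,\bar e)\gtrsim\sum_i|e^i|^4\gtrsim|e|_g^4.$$
Thus the holomorphic sectional curvature has a negative upper bound. All sectional curvatures are negative, so the Ricci curvature has such a bound too. This proves (2).
\qed

\medskip
{\bf Proof of Corollary \ref{farb}.} Choose $\ell_0$ smaller than the length of every closed geodesic on every surface in the given compact set, and apply Theorem \ref{mainmc}. The lifted metric on the Teichm\"uller space is complete, negatively curved and invariant, and the Teichm\"uller space is simply connected.
\qed

\medskip
{\bf Proof of Theorem \ref{mainwp}.} By Lemma \ref{wppos} and compactness it suffices to work in one boundary neighborhood, where $\sigma\asymp\prod u_\al$. Take $\eps=0$ in Theorem \ref{local}. By \eqref{metric}, the squared Weil-Petersson norm of $\xi$ is comparable to $\sum W(i)W(j)|\xi^{i\bar j}|^2$. Each node contributes at least $u_\al^3$ to the weight of a path, so
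$$\frac{W(i,j)}{W(i)W(j)}\geq W(i,j)\geq\prod_\al u_\al^3.$$
The upper bound for the sectional curvature now follows from \eqref{sect} and \eqref{lower}.

For the last statement, let $X_0$ have a single node $\al$, separating two components $v,v'$ which both have moduli. Let $e$ and $e'$ be coordinate vectors sitting at $v$ and $v'$. They have norms comparable to $1$ and are almost orthogonal. The tensor $\xi$ of \eqref{sect} satisfies $Q(\xi)\asymp W(v,v')=u_\al^3$. So the curvature of the corresponding plane is comparable to $-\sigma^3$.
\qed

\section{Appendix: the proof of Lemma \ref{pants}}

For a single parameter $x=u^2$ put
\begin{gather*}
f_x(\zeta)=\frac2u\tanh\frac{u\log\zeta}{2\ii},\qquad M_x=\begin{pmatrix}c&k\\k'&c\end{pmatrix},\\
c=\cosh\pi u,\qquad k=\frac{2\sinh\pi u}{u},\qquad k'=\frac{u\sinh\pi u}2.
\end{gather*}
These expressions are even in $u$, hence holomorphic in $x$, including at $x=0$. For $x\geq0$, the function $f_x$ is a developing map of $\rho_x$ into the upper half plane, with holonomy $M_x$. It takes the positive real $\zeta$-axis to the imaginary axis.

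We first show that the holonomy of a pair of pants extends holomorphically in $x=(x_1,x_2,x_3)$. Write $c_j,k_j,k_j'$ for the above quantities at $x_j$. For real $x\geq0$, normalize the first boundary generator to be $M_{x_1}$, with the seam joining the first two ends on the imaginary axis and the surface lying below the axis of $M_{x_1}$ when $x_1>0$. The second generator then has the form
$$\begin{pmatrix}c_2&b\\b'&c_2\end{pmatrix},\qquad bb'=c_2^2-1,\qquad k_1b'+k_1'b=-2(c_3+c_1c_2).$$
The last equation says that the product of the two generators has trace $-2c_3$. Thus $k_1b'$ and $k_1'b$ are the roots of
$$\lambda^2+2(c_3+c_1c_2)\lambda+(c_1^2-1)(c_2^2-1)=0,$$
and $k_1b'$ is the root of larger absolute value. The roots are distinct, because $(c_3+c_1c_2)^2>(c_1^2-1)(c_2^2-1)$. So $b'\neq0$ and $b=(c_2^2-1)/b'$ extend holomorphically near $x^0$. We obtain a holomorphic family of representations $\varrho_x$.

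Permuting the three ends cyclically gives two more such families. They are irreducible and have the same traces as $\varrho_x$, so they are conjugate to it by unique M\"obius transformations. Hence there are M\"obius transformations $N_j(x)$, holomorphic in $x$ and preserving the upper half plane for real $x\geq0$, such that the $j$-th boundary generator of $\varrho_x$ is $N_jM_{x_j}N_j^{-1}$. For real $x\geq0$, the image of the imaginary axis under $N_j$ contains a lift of a seam.

On the pair of pants with parameter $x^0$, choose disjoint closed annuli $r_j'\leq|\zeta_j|\leq r_j$ in the interiors of the three collars or cusps. Here $\zeta_j$ is the coordinate in which the developing map is $N_j\circ f_{x_j^0}$. Let $P'$ be the compact core which has these annuli as collars of its boundary.

We deform the developing map of $P'$ to a smooth $\varrho_x$-equivariant map $\mathcal D_x$ from the universal cover of $P'$ to the Riemann sphere, depending holomorphically on $x$. This is the usual Ehresmann-Thurston construction. On a neighborhood of a lift of the $j$-th annulus set $\mathcal D_x=N_j(x)\circ f_{x_j}$. Cover the rest of $P'$ by finitely many small discs, and extend over one disc at a time, shrinking the previous open sets slightly. On a chosen lift of the disc, use a fixed cut-off function to interpolate linearly between the map already defined and $\mathcal D_{x^0}$, and then extend equivariantly. Each step preserves holomorphic dependence on $x$.

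For $x$ near $x^0$, the map $\mathcal D_x$ is a local diffeomorphism. Its Beltrami coefficient descends to $P'$, is holomorphic in $x$, and vanishes on the three annuli. Fill in the discs $|\zeta_j|\leq r_j'$ and extend the coefficient by zero. By the Ahlfors-Bers theorem \cite{ab} we obtain a holomorphic family of spheres $P(x)$ with holomorphic coordinates $\zeta_j$.

For real $x\geq0$, the map $\mathcal D_x$ takes values in the upper half plane. It pulls back the hyperbolic metric to a conformal metric on $P'$, which is smooth in $x$ and equals $\rho_{x_j}$ on the $j$-th annulus. Extend this metric by $\rho_{x_j}$ down to $|\zeta_j|=e^{-\pi/(2\sqrt{x_j})}$. The result is a hyperbolic pair of pants with geodesic boundary or cusps and with holonomy $\varrho_x$. Its boundary lengths are $2\pi\sqrt{x_j}$, and by the choice of $N_j$ a seam runs along the positive real $\zeta_j$-axis. This proves the lemma.
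\qed

\end{document}
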